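# The Scott conjecture for free pro-$p$ groups and Demushkin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an automorphism of order $p^a$, $0\le a\le\infty$, of a free pro-$p$ group of rank $n$ has a fixed subgroup of rank at most $n$. This bound was conjectured by Herfort, Ribes and Zalesskii for automorphisms of $p$-power order, and was known for finite $a$. More generally, the fixed subgroup of any set of endomorphisms of a finitely generated free pro-$p$ group or a non-solvable Demushkin group is either inert or not finitely generated. For automorphisms of $p$-power order it is always inert. The proof uses the cohomology of the group relative to the fixed subgroup, together with relative cup products.

## 1. Introduction

Subgroups are closed, maps are continuous, and $d(G)$ is the minimal number of topological generators of $G$. A subgroup $H\le G$ is *inert* if $d(H\cap N)\le d(N)$ for all $N\le G$. In particular an inert subgroup satisfies $d(H)\le d(G)$.

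### Previous results

For an automorphism of a discrete free group of rank $n$, Gersten [Ge] proved that the fixed subgroup is finitely generated. Bestvina and Handel [BH] proved Scott's conjecture that its rank is at most $n$. Dicks and Ventura [DV] proved that it is inert.

Now let $F$ be a free pro-$p$ group of rank $n\ge 2$. The group $\operatorname{Aut}(F)$ is profinite, so its elements have supernatural orders.

* A non-trivial automorphism of order prime to $p$ has an infinitely generated fixed subgroup (Herfort–Ribes [HR2]). The same holds for non-trivial finite groups of automorphisms of order prime to $p$ (Semmen [Sem]).
* In 1995 Herfort, Ribes and Zalesskii [HRZ] conjectured that $d(\operatorname{Fix}\alpha)\le n$ if the order of $\alpha$ is a power of $p$. They proved this for $n=2$ and $\alpha$ of finite order.
* Scheiderer [Sc2] proved that the fixed subgroup of a finite $p$-group of automorphisms is a free factor. This settles the case of finite order.

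This leaves the automorphisms of order $p^\infty$, the counterpart of the case treated by Gersten and by Bestvina and Handel. To my knowledge, even finite generation of their fixed subgroups was unknown.

### New results

**Theorem 1.** *Let $F$ be a free pro-$p$ group of rank $n$, and let $\alpha\in\operatorname{Aut}(F)$ have order $p^a$ with $0\le a\le\infty$. Then $d(\operatorname{Fix}\alpha)\le n$.*

This is a special case of the next theorem. Let $\mathcal C$ be the class consisting of the free pro-$p$ groups of finite rank and the Demushkin groups with $d\ge3$. The latter include the pro-$p$ completions of closed orientable hyperbolic surface groups, and the maximal pro-$p$ Galois groups of $p$-adic fields containing $\mu_p$.

**Theorem 2.** *Let $G\in\mathcal C$, let $\Sigma$ be any set of endomorphisms of $G$, and let $H=\operatorname{Fix}\Sigma$.*

1. *There is an inert subgroup $K\ge H$ of $G$ such that the elements of $\Sigma$ restrict to automorphisms of $K$, and these generate a finite group of order prime to $p$.*
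2. *Suppose that each element of $\Sigma$ has all its eigenvalues on $G/\Phi(G)$ in $\{0,1\}$. (This holds for automorphisms of order $p^a$, $0\le a\le\infty$.) Then $H$ is inert.*
3. *In general, $H$ is either inert or not finitely generated.*

*If $G$ is Demushkin and $H\ne G$ is finitely generated, then $d(H)\le d(G)-1$.*

The last bound is sharp. In the pro-$p$ surface group of genus $g$, the Dehn twist $b_1\mapsto b_1a_1$ fixes $2g-1$ of the standard generators.

**Corollary 3.** *Let $G\in\mathcal C$ and let $\Gamma$ be any group of automorphisms of $G$. The elements with finite $\Gamma$-orbit form a closed inert subgroup.*

**Corollary 4.** *Let $F$ be free pro-$p$ of rank $n\ge1$. Let $\alpha_0,\dots,\alpha_m$ be automorphisms of $p$-power order (possibly $p^\infty$) in the same outer class, no two of which are conjugate by an inner automorphism. Then*
$$\sum_i\max\{0,\ d(\operatorname{Fix}\alpha_i)-1\}\le n-1 .$$

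### Method and credits

Following Wilkes [W], we study a subgroup $H\le G$ through the cohomology of the profinite pair $(G,H)$ and its cup products. The growth of $H^1(G,H;\mathbb F_p[G/V])$ defines a relative rank $r(G,H)$. We show in two situations that $G$ can be replaced by a subgroup of index $p$ without changing this rank: when infinitely many automorphisms fix $H$ (Proposition 4.2), and when the relative cohomology grows linearly (Proposition 4.3). The second result gives a finitely generated hull $K$ of $H$. The first shows that only finitely many automorphisms of $K$ fix $H$.

Several other ideas are borrowed.

* Normalised mod-$p$ Betti numbers are used as in [J1, JS].
* The principle that independence implies inertia is due to Antolín and Jaikin-Zapirain [AJ], and to Souza [So] for Demushkin groups. We include a short proof.
* Theorem 5.1 is a pro-$p$ counterpart of Jaikin-Zapirain's theorem on discrete free groups [J2] (see also [JKS]), whose proof descends through subgroups of index $2$.
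* Linearising automorphisms close to the identity is familiar from control theorems for Iwasawa algebras [Ar].
* Proposition 4.3 combines a self-extension argument from the theory of general quiver representations (cf. [CB]) with the double count underlying analytic rank [GW].

## 2. Conventions and quoted results

Put $k=\mathbb F_p$. Modules are finite $k$-vector spaces with a continuous action, and $H^i(G)=H^i(G;k)$. Thus $d(G)=\dim H^1(G)$.

We use the following standard facts on a finitely generated pro-$p$ group $G$ [RZ, Ser]. It is Hopfian. The terms $P_j$ of its lower $p$-central series, with $P_2=\Phi(G)$, are open and fully invariant, and form a base at $1$. The kernel of $\operatorname{Aut}(G)\to\operatorname{Aut}(G/\Phi(G))$ is pro-$p$. Fixed points of a finite group of automorphisms of order prime to $p$ lift from quotients. If $K$ is the intersection of a downward directed family of subgroups $U$, then $H^1(K)=\varinjlim H^1(U)$.

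We also quote the following results.

**(F1)** [Ser, I.4] Subgroups of free pro-$p$ groups are free, and open subgroups obey Schreier's formula. A Demushkin group $G\in\mathcal C$ is a Poincaré duality group of dimension $2$. Its subgroups of infinite index are free. Its open subgroups $U$ are Demushkin, with $d(U)-2=[G:U](d(G)-2)$. In particular $\mathcal C$ is closed under taking finitely generated subgroups.

**(F2)** [Sc2] The fixed subgroup of a finite $p$-group of automorphisms of a free pro-$p$ group of finite rank is a free factor.

**(F3)** (Brown's theorem for profinite groups [Sc1]; see also [He].) Let $E$ be a pro-$p$ group with a subgroup of index $p$ that has finite cohomological dimension and finite mod-$p$ cohomology. Then $E$ has finitely many conjugacy classes of subgroups $P$ of order $p$. For all large $n$, restriction $H^n(E)\to\bigoplus_{(P)}H^n(C_E(P))$ is bijective.

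**(F4)** (A consequence of the Kurosh theorem [HR1].) If $C$ is a finitely generated subgroup of a free pro-$p$ product $G=A\amalg B$, then $\sum_{x\in C\backslash G/A}d(C\cap xAx^{-1})\le d(C)$.

We use (F3) only for Demushkin groups, and (F4) only for Corollary 4.

## 3. A relative rank

In Sections 3 and 4, $G$ is any finitely generated pro-$p$ group. The subgroup $H\le G$ need not be finitely generated.

We work with the cochain model of relative cohomology. Thus $H^*(G,H;M)$ is the cohomology of the complex of inhomogeneous cochains $G^i\to M$ that vanish on $H^i$. We have $H^0(G,H;M)=0$, and $H^1(G,H;M)$ is the space of cocycles $c\in Z^1(G;M)$ that vanish on $H$. A short exact sequence of modules gives a long exact sequence. Put
$$Y(G,H;M)=\operatorname{im}\bigl(Z^1(G;M)\to Z^1(H;M)\bigr)\cong Z^1(G;M)/H^1(G,H;M).$$

For an open normal subgroup $V$ of $G$ write
$$q=[G:V],\qquad \Lambda=\Lambda_V=k[G/V],\qquad Y_V=Y(G,H;\Lambda_V).$$
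The group $G$ acts on $\Lambda$ from the left. Right multiplication makes $Y_V$ and $H^1(G,H;\Lambda)$ into right $\Lambda$-modules. Limits and the notation $o(q)$ refer to $V\to1$.

**Lemma 3.1.** *The limit $b(G,H)=\lim_V\dim H^1(G,H;\Lambda_V)/q$ exists. Every module $M$ satisfies*
$$\dim H^1(G,H;M)\ge b(G,H)\dim M .$$

*Proof.* The function $h(M)=\dim H^1(G,H;M)$ is subadditive on short exact sequences. Suppose that $V$ acts trivially on $M$. Then $M\otimes\Lambda_V\cong\Lambda_V^{\dim M}$. This module also has a filtration with $q$ factors isomorphic to $M$, because $G/V$ is a $p$-group. Hence $h(\Lambda_V)\dim M\le q\,h(M)$. It follows that $h(\Lambda_V)/q$ is non-increasing as $V$ shrinks, and that its limit is $\inf_{M\ne 0} h(M)/\dim M$. ∎

Define
$$r(G,H)=\lim_V\frac{\dim Y_V}{q}=b(G,1)-b(G,H),\qquad r(G)=r(G,G)=b(G,1).$$
By Shapiro's lemma, $\dim Z^1(G;\Lambda_V)=d(V)+q-1$. So for $G\in\mathcal C$, (F1) gives
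$$r(G)=\begin{cases}d(G)&G\text{ free},\\ d(G)-1&G\text{ Demushkin},\end{cases}\qquad \dim Z^1(G;\Lambda_V)\le r(G)q+1. \tag{1}$$

**Lemma 3.2.** *Let $H\le L\le G$ with $L$ finitely generated. Then*
$$r(G,H)\le r(L,H)\le r(L),\qquad r(G,H)\le r(G,L)\le r(L),$$
*and $r(L,H)-r(G,H)\le r(L)-r(G,L)$.*

*Proof.* As an $L$-module, $\Lambda_V$ is a sum of copies of $k[L/L\cap V]$. Hence $r(L,H)=\lim\dim Y(L,H;\Lambda_V)/q$ and $r(L)=\lim\dim Z^1(L;\Lambda_V)/q$. Restriction to $H$ maps the spaces $Y(G,L;\Lambda)\subseteq Z^1(L;\Lambda)$ onto the spaces $Y(G,H;\Lambda)\subseteq Y(L,H;\Lambda)$ respectively. All the inequalities follow. ∎

Call a finitely generated subgroup $L$ *independent* in $G$ if $r(G,L)=r(L)$. In that case Lemma 3.2 gives $r(L,H)=r(G,H)$ for all $H\le L$.

For a function $f\colon G/V\to k$, let $m_f$ be the linear operator on $\Lambda$ with $m_f(x)=f(x)x$ for $x\in G/V$. We write $1_S$ for the indicator function of a set $S$. We need the following form of Shapiro's lemma.

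**(S)** If $U$ is open in $L$ and $N$ is a $U$-module, then restriction followed by projection to the identity component maps $Z^1(L;\operatorname{Ind}_U^LN)$ onto $Z^1(U;N)$.

Indeed, this map is bijective on $H^1$ and surjective on coboundaries.

**Lemma 3.3.** *If $L$ is independent in $G$ and $U$ is open in $G$, then $L\cap U$ is independent in $U$.*

*Proof.* Take $V\le U$. Restriction followed by $m_{1_U}$ gives the vertical maps in the commutative square
$$\begin{array}{ccc}Z^1(G;\Lambda)&\longrightarrow&Z^1(L;\Lambda)\\ \downarrow&&\downarrow\\ Z^1(U;k[U/V])&\longrightarrow&Z^1(L\cap U;k[U/V]).\end{array}$$
The right vertical map is onto by (S), because the $L$-submodule $k[LU/V]\subseteq\Lambda$ is induced from the $(L\cap U)$-module $k[U/V]$. Independence of $L$ says that the top map has a cokernel of dimension $o(q)$. Hence so does the bottom map. ∎

## 4. Tight subgroups

Call an open subgroup $U\ge H$ *tight* if $r(U,H)=r(G,H)$.

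Let $f\colon G\to k$ be locally constant, with $f(hg)=f(g)$ for $h\in H$. For small $V$ the operator $m_f$ is defined and $H$-linear, so it acts on $Z^1(H;\Lambda)$. Put
$$\delta_V(f)=\dim\,(Y_V+m_fY_V)/Y_V .$$
Constants have $\delta_V=0$. Both $\delta_V(f+f')$ and $\delta_V(ff')$ are at most $\delta_V(f)+\delta_V(f')$. For the product, note that $m_{f'}Y_V\subseteq Y_V+T$ implies $m_{ff'}Y_V\subseteq m_fY_V+m_fT$.

**Lemma 4.1.** *Let $U\ge H$ be open, and let $A_U$ be the algebra of functions $U\backslash G\to k$.*

1. *If $U$ is tight, then $\delta_V(f)=o(q)$ for all $f\in A_U$.*
2. *If $f_1,\dots,f_s$ generate $A_U$ and $\liminf_V\sum_i\delta_V(f_i)/q=0$, then $U$ is tight.*

*Proof.* For $V\le U$ put
$$\widehat Y=\sum_{f\in A_U}m_fY_V=\bigoplus_{Ug\in U\backslash G}m_{1_{Ug}}Y_V .$$
Right multiplication by $g$ maps $m_{1_U}Y_V$ onto $m_{1_{Ug}}Y_V$. By (S), $m_{1_U}Y_V=Y(U,H;k[U/V])$. Therefore
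$$\dim(\widehat Y/Y_V)/q\longrightarrow r(U,H)-r(G,H).$$
This proves (1). For (2), we have $\dim\widehat Y/Y_V\le\sum_{Ug}\delta_V(1_{Ug})$. Each $1_{Ug}$ is a polynomial in the $f_i$, so this sum is at most $C\sum_i\delta_V(f_i)$ with $C$ independent of $V$. ∎

The algebras $A_U$ and $A_{U'}$ generate $A_{U\cap U'}$. Hence *a finite intersection of tight subgroups is tight*.

The space $H^1(G,H;k)$ consists of the homomorphisms $\chi\colon G\to k$ that vanish on $H$. Put
$$X(G,H)=\{\chi\in H^1(G,H;k):\ \ker\chi\text{ is tight}\}.$$
Since $\chi$ generates $A_{\ker\chi}$, Lemma 4.1 gives
$$\chi\in X(G,H)\iff\delta_V(\chi)=o(q)\iff\liminf_V\delta_V(\chi)/q=0. \tag{2}$$
In particular $X(G,H)$ is a subspace.

### Tight subgroups from automorphisms

**Proposition 4.2.** *If infinitely many automorphisms of $G$ fix $H$ pointwise, then $X(G,H)\ne0$.*

*Proof.* **Step 1: linearising an automorphism.** Let $i\ge2$. Since $G/P_i$ is finite, some automorphism $\alpha\ne1$ fixes $H$ pointwise and acts trivially on $G/P_i$. Let $j\ge i$ be maximal such that $\alpha$ acts trivially on $G/P_j$. Then $g\mapsto g^{-1}\alpha(g)P_{j+1}$ is a non-trivial homomorphism $G\to P_j/P_{j+1}$. It kills $H$ and $\Phi(G)$, and hence $P_j$.

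Put $V=P_j$. Choose a hyperplane $V'/P_{j+1}$ of $V/P_{j+1}$ that does not contain the image of this homomorphism. Then $V'$ is normal and $\alpha$-invariant. Let $z$ generate the central subgroup $V/V'$ of $G/V'$. In $G/V'$ we have
$$\alpha(g)=g\,z^{\chi(g)}$$
for some non-zero $\chi\in H^1(G,H;k)$.

The space $H^1(G,H;k)$ is finite. So, letting $i\to\infty$, we obtain a sequence of triples $(\alpha,V,V')$ with $V\to1$ and with the same $\chi$. By (2), it suffices to show that $\delta_V(\chi)=o(q)$ along this sequence.

Write $\Lambda'=\Lambda_{V'}$ and $\varepsilon=z-1\in\Lambda'$. Then $\varepsilon$ is central, $\varepsilon^p=0$, and $\varepsilon^l\Lambda'/\varepsilon^{l+1}\Lambda'\cong\Lambda$ for $0\le l<p$. Expanding $z^{\chi(g)}=(1+\varepsilon)^{\chi(g)}$ gives
$$\alpha(a)\equiv a+\varepsilon\,m_\chi(a)\pmod{\varepsilon^2\Lambda'}\qquad(a\in\Lambda'). \tag{3}$$

**Step 2: filtering by powers of $\varepsilon$.** Let $T$ be a finite-dimensional space of $\Lambda'$-valued functions with $\varepsilon T\subseteq T$. Take the members of $T$ with values in $\varepsilon^l\Lambda'$ and reduce them modulo $\varepsilon^{l+1}$. This gives a space $T_l$ of $\Lambda$-valued functions, and
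$$T_0\subseteq T_1\subseteq\dots\subseteq T_{p-1},\qquad\sum_l\dim T_l=\dim T .$$

First take $T=Z^1(G;\Lambda')$. Each $T_l$ lies in $Z^1(G;\Lambda)$. We have $\dim T=p\,r(G)q+o(q)$ and $\dim Z^1(G;\Lambda)=r(G)q+o(q)$. Hence $T_0$ has codimension $o(q)$ in $Z^1(G;\Lambda)$.

Next apply the construction to $Y'=Y_{V'}$, and write $r=r(G,H)$. The space $Y'_0$ is the restriction of $T_0$ to $H$, so it has codimension $o(q)$ in $Y_V$. Thus $\dim Y_0'=rq+o(q)$. Since $\dim Y'=prq+o(q)$,
$$\dim Y'_1\le\dim Y'-(p-1)\dim Y'_0=rq+o(q). \tag{4}$$

**Step 3: using that $\alpha$ fixes $H$.** If $c\in Z^1(G;\Lambda')$, then $\alpha\circ c\circ\alpha^{-1}$ is a cocycle whose restriction to $H$ is $\alpha\circ c|_H$. So $Y'$ is stable under $y\mapsto\alpha\circ y-y$. By (3), this gives $m_\chi Y'_0\subseteq Y'_1$. Therefore $Y'_0+m_\chi Y'_0\subseteq Y'_1$. Since $Y_0'$ has codimension $o(q)$ in $Y_V$, (4) yields
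$$\dim(Y_V+m_\chi Y_V)\le rq+o(q)=\dim Y_V+o(q).\qquad∎$$

### Tight subgroups from cup products

**Proposition 4.3.** *If $G$ is infinite, then $\dim X(G,H)\ge b(G,H)$.*

*Proof.* Write $b=b(G,H)$ and $X=X(G,H)$. For a given $V$ put
$$W=H^1(G,H;\Lambda),\qquad\Xi=Z^1(G;\operatorname{End}_k\Lambda),\qquad\eta=2(\dim W-bq),$$
where $G$ acts on $\operatorname{End}_k\Lambda$ by conjugation. Both spaces are finite, and $0\le\eta=o(q)$. Consider the relative cup product
$$\Xi\times W\to H^2(G,H;\Lambda),\qquad(\xi\cup w)(g,g')=\xi(g)\bigl(g\,w(g')\bigr).$$
Let $\nu(w)$ be the rank of the linear map $\xi\mapsto[\xi\cup w]$. Then $\nu(w-w')\le\nu(w)+\nu(w')$.

**Step 1: many elements $w$ have small $\nu(w)$.** Each $\xi\in\Xi$ defines an extension $0\to\Lambda\to M_\xi\to\Lambda\to0$, where $M_\xi=\Lambda\oplus\Lambda$ and
$$g(u,v)=\bigl(gu+\xi(g)(gv),\ gv\bigr).$$
Its connecting map $W\to H^2(G,H;\Lambda)$ is $w\mapsto[\xi\cup w]$. By the long exact sequence and Lemma 3.1, this map has rank
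$$2\dim W-\dim H^1(G,H;M_\xi)\le\eta .$$
So the proportion of pairs $(\xi,w)$ with $[\xi\cup w]=0$ is at least $p^{-\eta}$. This proportion is also the average of $p^{-\nu(w)}$ over $W$. Putting $S=\{w\in W:\nu(w)\le\eta+1\}$, we get $p^{-\eta}\le|S|/|W|+p^{-\eta-1}$. Hence
$$|S|\ge p^{-\eta-1}|W|\ge p^{\,bq-\eta-1}. \tag{5}$$

**Step 2: cup products bound $\delta_V$.** For $\chi\in H^1(G,H;k)$ and $c\in Z^1(G;\Lambda)$ put $(c\cup\chi)(g,g')=\chi(g')c(g)$. We claim that, for $V\le\Phi(G)$,
$$\delta_V(\chi)\le\operatorname{rank}\bigl(Z^1(G;\Lambda)\to H^2(G,H;\Lambda),\ c\mapsto[c\cup\chi]\bigr). \tag{6}$$
Let $e(g)=m_\chi(c(g))-\chi(g)c(g)$. The identity $m_\chi(ga)=\chi(g)ga+g\,m_\chi(a)$ gives
$$g\,e(g')-e(gg')+e(g)=\chi(g')c(g).$$
That is, $de=c\cup\chi$. If $[c\cup\chi]=0$, then $de=de'$ for a cochain $e'$ that vanishes on $H$. The cocycle $e-e'$ restricts to $m_\chi\circ c$ on $H$, so $m_\chi(c|_H)\in Y_V$. This proves (6).

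**Step 3: extracting a character.** We claim that for each non-zero $w\in W$ there is a non-zero $\chi\in H^1(G,H;k)$ that vanishes wherever $w$ does and satisfies $\delta_V(\chi)\le\nu(w)$.

Since $G/V$ is a $p$-group, the right module $w\Lambda$ contains a non-zero invariant element $wa$. Its values are multiples of $N=\sum_{x\in G/V}x$. So $w(g)a=\chi(g)N$ for a non-zero homomorphism $\chi$, which vanishes wherever $w$ does.

Evaluation at $N$ is a surjection of left $\Lambda$-modules $\operatorname{End}_k\Lambda\to\Lambda$, so it has a $G$-linear section $\sigma$. Let $R_a\in\operatorname{End}_k\Lambda$ be right multiplication by $a$, which commutes with $G$. For $c\in Z^1(G;\Lambda)$, the map $\xi(g)=\sigma(c(g))\circ R_a$ belongs to $\Xi$, and
$$(\xi\cup w)(g,g')=\sigma(c(g))\bigl(\chi(g')N\bigr)=\chi(g')c(g).$$
Thus every class $[c\cup\chi]$ has the form $[\xi\cup w]$. The claim follows from (6).

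**Step 4: counting.** By (2), $\liminf\delta_V(\chi)/q>0$ for each of the finitely many $\chi\in H^1(G,H;k)\setminus X$. Since $G$ is infinite, $2\eta+2=o(q)$. So for all small $V$, the inequality $\delta_V(\chi)\le2\eta+2$ forces $\chi\in X$.

Let $s=\dim X$. Choose $g_1,\dots,g_s\in G$ such that no non-zero element of $X$ vanishes on all of them. We claim that, for small $V$, the map
$$S\to\Lambda^s,\qquad w\mapsto(w(g_1),\dots,w(g_s))$$
is injective. Suppose that $w\ne w'$ have the same image. Step 3 applied to $w-w'$ gives a non-zero $\chi$ that vanishes on every $g_i$ and has $\delta_V(\chi)\le2\eta+2$. Then $\chi\in X$, a contradiction.

Now (5) gives $sq\ge bq-\eta-1$. Dividing by $q$ and letting $V\to1$ gives $s\ge b$. ∎

## 5. Hulls and inertia

The *hull* of $H$ in $G$ is the intersection of all tight subgroups.

**Theorem 5.1.** *Let $G\in\mathcal C$, let $H\le G$ be any subgroup, and let $K$ be its hull.*

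1. *$K$ is finitely generated and independent in $G$, and $r(K)=r(K,H)=r(G,H)$.*
2. *$K$ lies in every finitely generated $L$ with $H\le L\le G$ and $r(L,H)\le r(G,H)$. In particular, $K$ lies in every finitely generated $L\ge H$ with $r(L)\le r(G,H)$.*

*Proof.* (2) By Lemma 3.2, every open $U\ge L$ satisfies $r(G,H)\le r(U,H)\le r(L,H)$, and so is tight. The intersection of these subgroups is $L$.

(1) We may assume $G\ne1$. Put $r=r(G,H)$. By Lemma 3.2, it suffices to prove that $K$ is finitely generated with $r(K)\le r$.

Let $U$ be tight. If $\chi\in X(U,H)$, then $\ker\chi$ is tight in $G$, so $\chi$ vanishes on $K$. By Proposition 4.3, the image of $H^1(U)\to H^1(K)$ has dimension at most
$$d(U)-b(U,H)=d(U)-r(U)+r .$$
The space $H^1(K)$ is the directed union of these images. By (1) of Section 3, we obtain $d(K)\le r$ if $G$ is free, and $d(K)\le r+1$ if $G$ is Demushkin. This proves $r(K)\le r$ unless $G$ is Demushkin and $K$ is a non-trivial free group of finite rank.

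In that remaining case we first show that $r(K,H)\le r$. Any homomorphism from $K$ to a finite group extends to $KN$ for some open normal subgroup $N$ of $G$. By compactness, $KN$ contains a tight subgroup.

Let $Q$ be a finite quotient of $K$, and let $c_1,\dots,c_s$ be a basis of $Z^1(K;kQ)$. These data define a homomorphism $K\to(kQ)^s\rtimes Q$. Extend it to a tight subgroup $U$. Then $Q$ is a quotient of $U$, and every cocycle $K\to kQ$ extends to $U$. By formula (1) and Lemma 3.1,
$$\dim Y(K,H;kQ)\le\dim Y(U,H;kQ)\le r(U)|Q|+1-b(U,H)|Q|=r|Q|+1 .$$
Since $K$ is infinite, passing to the limit gives $r(K,H)\le r$.

Now apply the free case to $H\le K$. It gives a finitely generated $K'$ with $H\le K'\le K$ and $r(K')=r(K,H)\le r$. By part (2), $K'=K$. ∎

**Proposition 5.2.** *Let $L$ be independent in $G\in\mathcal C$. Then $L$ is inert. If $L\ne G$, then $d(L)\le r(G)$.*

*Proof.* We may assume $L\ne G$. We have $r(L)=r(G,L)\le r(G)$. If $G$ is Demushkin, then its proper open subgroups have larger $r$, so $L$ has infinite index. Thus in all cases $L$ is free and $d(L)=r(L)\le r(G)$.

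Let $N\le G$ be finitely generated and put $J=L\cap N$. For open $U\ge N$, Lemmas 3.3 and 3.2 give
$$r(L\cap U,J)=r(U,J)\le r(N)\le d(N).$$
By Theorem 5.1, the hull of $J$ in the free group $L\cap U$ has rank at most $d(N)$. Restriction $H^1(L\cap U)\to H^1(J)$ factors through the cohomology of this hull, so its image has dimension at most $d(N)$. The space $H^1(J)$ is the directed union of these images. Hence $d(J)\le d(N)$. ∎

## 6. Automorphisms of finite order

This section supplies the Demushkin counterparts of the theorems of Scheiderer and Semmen. It is not needed for Theorem 1.

The non-abelian groups in $\mathcal C$ are those with $r\ge2$. It is well known that they, and hence their open subgroups, have trivial centre. It follows that *a non-trivial automorphism of such a group has a fixed subgroup of infinite index*. Indeed, suppose that $\alpha$ fixes an open normal subgroup $V$ pointwise. Then $z=g^{-1}\alpha(g)$ centralises $V$, so it is central in $\langle z,V\rangle$ and therefore trivial.

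**Lemma 6.1.** *Let $G\in\mathcal C$ be Demushkin and let $\alpha\in\operatorname{Aut}(G)$ have order $p$. Then $C=\operatorname{Fix}\alpha$ satisfies $d(C)\le1$.*

*Proof.* The group $C$ has infinite index, so it is free. Put $P=\langle\alpha\rangle$, $V_0=G$, $V_{j+1}=\Phi(V_j)$ and $E_j=V_j\rtimes P$. Write $E=E_0$ and $E'=E_2$. For large $n$ we estimate the rank of
$$\operatorname{cor}\colon H^n(E')\to H^n(E)$$
in two ways.

*The rank is at most $1$.* Corestriction is induced by the maps of $E$-modules $k[E/E_2]\to k[E/E_1]\to k$. The Hochschild–Serre spectral sequences for $G\lhd E$ with these coefficients are
$$H^a(P;H^b(V_j))\Rightarrow H^{a+b}(E_j).$$
The maps between them are induced by $\operatorname{cor}\colon H^b(V_{j+1})\to H^b(V_j)$. For $b=0$ this is multiplication by the index, hence zero. For $b=1$ it is Poincaré dual to restriction $H^1(V_j)\to H^1(\Phi(V_j))$, hence also zero. So the composite of the two corestrictions kills the part of the filtration of $H^n(E')$ coming from the rows $b=0,1$. The quotient by this part is a subquotient of $H^{n-2}(P;H^2(V_2))\cong k$.

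*The rank is at least $d(C)$.* Put $Z=C_E(P)=N_E(P)=C\times P$ and $Z'=C_{E'}(P)=(C\cap V_2)\times P$. Let $y\in H^n(Z')$. By (F3), some $x\in H^n(E')$ restricts to $y$ on $Z'$, and restricts to zero on $C_{E'}(P')$ for every subgroup $P'$ of order $p$ that is not $E'$-conjugate to $P$.

Apply the double coset formula to $\operatorname{res}_Z\operatorname{cor}x$. The term for $ZgE'$ factors through $H^n(Z\cap gE'g^{-1})$. If this intersection does not contain $P$, then it embeds in the free group $C$, and the term vanishes. Otherwise the intersection is conjugate by $g$ to $C_{E'}(g^{-1}Pg)$. The term then vanishes unless $g^{-1}Pg$ is $E'$-conjugate to $P$, that is, unless $g\in ZE'$. Hence
$$\operatorname{res}_Z\operatorname{cor}x=\operatorname{cor}_{Z'}^{Z}y .$$
Since $\operatorname{cd}C\le1$, corestriction $H^1(C\cap V_2)\to H^1(C)$ is onto. So the image of $\operatorname{cor}_{Z'}^Z$ contains $H^1(C)\otimes H^{n-1}(P)$, which has dimension $d(C)$. ∎

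**Lemma 6.2.** *Let $G\in\mathcal C$ be non-abelian, and let $B\ne1$ be a finite group of automorphisms of order prime to $p$. Then $C=\operatorname{Fix}B$ is not finitely generated.*

*Proof.* Let $V$ run through the subgroups $P_j$. Fixed points lift from $G/V$, and $\operatorname{Fix}\beta$ has infinite index for $1\ne\beta\in B$. So each such $\beta$ has $o(q)$ fixed points on $G/V$. As a $B$-module, $k[G/V]$ is therefore the sum of $q/|B|-o(q)$ copies of $kB$ and a module of dimension $o(q)$.

For a $(G\rtimes B)$-module $M$ put
$$e(M)=\sum_{i=0}^2(-1)^i\dim H^i(G\rtimes B;M).$$
This function is additive, and $G$ acts trivially on simple modules. So $e(M)$ depends only on the restriction of $M$ to $B$, and is $O(\dim M)$. By Shapiro's lemma, $e(kB)=1-r(G)$ and $e(k[G/V])=\sum_i(-1)^i\dim H^i(V)^B$. It follows that
$$\dim H^1(V)^B\ge\frac{r(G)-1}{|B|}\,q-o(q).$$

The group $C\cap V$ maps onto $(V/\Phi(V))^B$, which has the same dimension as $H^1(V)^B$. So $d(C\cap V)$ grows at least linearly in $q$. If $C$ were finitely generated, we would have $d(C\cap V)\le d(C)\,[C:C\cap V]=o(q)$, because $C$ has infinite index. ∎

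## 7. Proofs of the main results

### Proof of Theorem 2

Let $K$ be the hull of $H=\operatorname{Fix}\Sigma$. By Theorem 5.1 and Proposition 5.2, $K$ lies in $\mathcal C$, is inert, and satisfies $r(K)=r(K,H)=r(G,H)$.

**(1)** Let $\varphi\in\Sigma$. The subgroup $\varphi(K)$ contains $H$, and $r(\varphi(K))\le r(K)$. Indeed, by formula (1) this inequality could fail only if $K$ were Demushkin and $\varphi(K)$ were free of rank $d(K)$. But a surjection from a $d$-generator pro-$p$ group onto a free pro-$p$ group of rank $d$ is an isomorphism.

Theorem 5.1(2) now gives $K\le\varphi(K)$. The image of $\varphi(K)$ in $G/P_j$ is a quotient of the image of $K$, so the two images coincide for every $j$. Hence $\varphi(K)=K$. Since $K$ is Hopfian, $\varphi|_K$ is an automorphism.

Let $A$ be the group of all automorphisms of $K$ that fix $H$ pointwise. If $\chi\in X(K,H)$, then $r(\ker\chi,H)=r(G,H)$, so $K\le\ker\chi$ by Theorem 5.1(2). Thus $X(K,H)=0$. By Proposition 4.2, $A$ is finite.

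Suppose that $\alpha\in A$ has order $p$, and let $L$ be its fixed subgroup in $K$. Then $H\le L<K$. By (F2) if $K$ is free, and by Lemma 6.1 if $K$ is Demushkin, $L$ is finitely generated and $r(L)\le r(K)$. This contradicts Theorem 5.1(2). So $|A|$ is prime to $p$.

**(2)** Let $\varphi\in\Sigma$. In the profinite monoid $\operatorname{End}(G)$, the sequence $\varphi^{n!}$ converges to an idempotent $e$. The subgroup $R=e(G)$ is a retract on which $\varphi$ acts as an automorphism. It contains $K$, because $\varphi|_K$ has finite order.

As $R$ is a retract, $R/\Phi(R)$ embeds in $G/\Phi(G)$. By hypothesis, $\varphi$ therefore acts unipotently on $R/\Phi(R)$. Hence $(\varphi|_R)^{p^n}\to1$, so the order of $\varphi|_K$ is a power of $p$. By part (1), $\varphi|_K=1$. Thus $H=K$, which is inert.

**(3)** Let $B\le A$ be generated by the restrictions of the elements of $\Sigma$. Then $H$ is the fixed subgroup of $B$ in $K$. If $B=1$, then $H=K$ is inert.

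Suppose that $B\ne1$. If $K\cong\mathbb Z_p$, then $H=1$, which forces $r(K)=0$, a contradiction. So $K$ is non-abelian, and Lemma 6.2 shows that $H$ is not finitely generated.

Finally, if $H$ is finitely generated, we have just seen that $H=K$ is independent. The last assertion of the theorem follows from Proposition 5.2. ∎

Theorem 1 is part (2) with $G=F$ and $\Sigma=\{\alpha\}$.

### Proof of Corollary 3

Replacing $\Gamma$ by its closure does not change the set of elements with finite orbit. For $j\ge2$, let $\Gamma_j$ be the kernel of the action of $\Gamma$ on $G/P_j$. These open subgroups form a base at $1$ in $\Gamma$. So the set in question is the ascending union of the subgroups $H_j=\operatorname{Fix}\Gamma_j$.

Each $H_j$ is inert by Theorem 2(2). Let $N$ be the closure of their union. Every finite quotient of $N$ is an image of some $H_j$, so $d(N)\le d(G)$. Then $N/\Phi(N)$ is finite and some $H_j$ maps onto it. Hence $N=H_j$. ∎

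### Proof of Corollary 4

We use the standard device of adjoining one generator for each further representative. We may discard the $\alpha_i$ with trivial fixed subgroup. Write $\alpha_i(x)=u_i\alpha_0(x)u_i^{-1}$ with $u_0=1$.

Let $F'=F\amalg F(t_1,\dots,t_m)$ and put $t_0=1$. Extend $\alpha_0$ to an automorphism $\alpha$ of $F'$ by $\alpha(t_i)=t_iu_i$. It is unipotent on $F'/\Phi(F')$. So $C=\operatorname{Fix}\alpha$ has rank at most $n+m$ by Theorem 1. Direct substitution gives
$$C\cap t_iFt_i^{-1}=t_i(\operatorname{Fix}\alpha_i)t_i^{-1}.$$

The double cosets $Ct_iF$ are distinct. Indeed, suppose that $t_j=ct_if$ with $c\in C$ and $f\in F$. Applying $\alpha$ gives $u_j=f^{-1}u_i\alpha_0(f)$. So $\alpha_j$ is conjugate to $\alpha_i$ by an inner automorphism, and $i=j$.

By (F4), $\sum_{i=0}^m d(\operatorname{Fix}\alpha_i)\le n+m$. Subtracting $m+1$ gives the result. ∎
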